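\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Blow-up for a resonant harmonic oscillator]{Blow-up of all small radial solutions of a resonant semilinear quantum harmonic oscillator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hamiltonian equation
$$i\psi_t=(-\Delta+|x|^2)\psi-(\Re\psi)^p,\qquad x\in\R^d,$$
where the odd integer $p$ is large and $d$ is large in terms of $p$. Adding a generic Hermite multiplier to it is known to make small smooth solutions almost global. We prove that, without the multiplier, every small nonzero radial solution blows up in finite time, in both time directions. The lifespan for the datum $\e\psi_0$ is of order exactly $\e^{1-p}$, which is the time given by the local theory. Moreover, zero is the only smooth radial solution, of any size, that exists for all $t\in\R$.
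\end{abstract}

\maketitle

\section{Introduction, statement of the results}

This paper is concerned with the fate of small solutions of
\begin{equation}\label{gen}
i\psi_t=(-\Delta+|x|^2+M)\psi+\partial_2g(\psi,\bar\psi),\qquad x\in\R^d,
\end{equation}
in the fully resonant case $M=0$. In \eqref{gen}, $g$ is smooth, $g(\psi,\bar\psi)$ is real and vanishes to order at least three at the origin, and $M$ is an operator which is diagonal in the Hermite basis. We write $T=-\Delta+|x|^2$, and we denote by $\tilde H^s$ the domain of $T^{s/2}$, with norm $\|\psi\|_s=\|T^{s/2}\psi\|_{L^2}$.

Gr\'ebert, Imekraz and Paturel \cite[Theorem 1.1 and Section 3.2]{GIP} proved almost global existence for almost every $M$ in a class of decaying multipliers. For every $n$ and every large $s$, a solution of size $\e$ in $\tilde H^s$ keeps that size for times $\e^{-n}$. They left aside the case $M=0$, and observed that any instability in this regime has to come from resonances. The question matters most when the nonlinearity is energy-supercritical, since then it is not even known whether small solutions are global.

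We show that the resonances can destroy all small radial solutions, as quickly as the local theory permits. We take $M=0$ and $g=-\frac{2}{p+1}\big(\frac{\psi+\bar\psi}2\big)^{p+1}$ with $p$ odd, that is
\begin{equation}\label{eq}
i\psi_t=T\psi-(\Re\psi)^p,\qquad \psi|_{t=0}=\psi_0 .
\end{equation}
For $s>d/2$ there is a unique maximal solution in $\tilde H^s$, defined on an interval $(-T_-,T_+)$ with $T_\pm\ge c\|\psi_0\|_s^{1-p}$. It is radial if $\psi_0$ is radial, and $\|\psi(t)\|_{L^\infty}$ is unbounded near any finite endpoint. The energy
$$E=\int_{\R^d}\Big(|\nabla\psi|^2+|x|^2|\psi|^2-\frac2{p+1}(\Re\psi)^{p+1}\Big)dx$$
is conserved.

\begin{theorem}\label{main}
There is $p_0$ such that, for every odd $p\ge p_0$, there is $d_0(p)$ for which the following holds. Let $d\ge d_0(p)$ and $s\geq d$.
\begin{itemize}
\item[(i)] The only radial solution of \eqref{eq} in $C(\R,\tilde H^s)$ is $\psi=0$.
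\item[(ii)] There is $\e_0>0$ such that every radial $\psi_0$ with $0<\|\psi_0\|_s\le\e_0$ has $T_+<\infty$ and $T_-<\infty$.
\item[(iii)] For every nonzero radial $\psi_0\in\tilde H^s$ there are $c,C>0$ such that, for all small $\e>0$,
$$c\,\e^{1-p}\le T_\pm(\e\psi_0)\le C\,\e^{1-p}.$$
\end{itemize}
\end{theorem}

For instance, the solution issued from $\e e^{-|x|^2/2}$ blows up at a time of order $\e^{1-p}$. By \cite{GIP}, the same datum lives longer than any power of $1/\e$ once a generic multiplier is added. Assertion (i) also excludes all nonzero radial periodic or quasi-periodic solutions, although the origin is an elliptic equilibrium. Small data have positive energy, so the convexity arguments of Glassey \cite{Gl} and Levine \cite{Le} do not yield their blow-up.

Almost global existence has been established for many non-resonant equations; see \cite{BG,BDGS} and, for arbitrary compact manifolds, \cite{BBGI}. For resonant semilinear Schr\"odinger equations, the known instabilities are transfers of energy along global solutions. On $\mathbb T^2$, large finite growth of Sobolev norms is due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} (see \cite{BGL} for the case of a potential), and infinite growth to Chen \cite{Ch}. The resonant system of the planar trap is studied in \cite{GHT}. Finite time blow-up for supercritical equations is constructed in \cite{MRRS,BCGS,OAI}, but from data which are already close to a collapsing profile.

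That arbitrarily small data may collapse in a resonant trap, on the first nonlinear time scale, is the scenario found numerically by Bizo\'n and Rostworowski \cite{BR} for anti-de Sitter space. Moschidis \cite{Mo} proved an instability of that space for the Einstein--Vlasov system. Trapped Schr\"odinger equations have been studied as non-relativistic models of this phenomenon \cite{BMP,BEF}. To our knowledge, Theorem \ref{main} is the first proof of finite time blow-up from arbitrarily small smooth data for an equation of the form \eqref{gen}.

The result has limits. We do not compute $p_0$ and $d_0$, and we do not describe the singularity. The proof uses that $(\Re\psi)^p$ generates harmonics, so it does not cover the gauge invariant nonlinearity $|\psi|^{p-1}\psi$, for which small standing waves exist.

\medskip
Here is an outline of the method. We do not follow the cascade of energy. Instead, we assume that a solution lives too long, place it under the smallest envelope of the form $|x|^{-bd}$, with $b\approx1/p$, and look at a point of contact as $d\to\infty$.

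Virial identities with singular weights show that the solution is exponentially weakly nonlinear near this point. Suitably rescaled, it solves a Cauchy--Riemann equation with a magnetic term, and oscillates in time at a definite frequency $\omega$. The nonlinearity therefore radiates at the harmonic frequency $k\omega$. We choose the slope $b$ so that this radiation is produced precisely at the point of contact. A point source feeds the frequency $k\omega$ about $k^{d/2}$ times faster than it feeds $\omega$, so the emitting profile stays frozen for a very long time. Since the linear flow is periodic, the successive emissions add up in phase, and the harmonic eventually crosses the envelope. This is a contradiction.

Several tools are borrowed. Localized virial identities are classical; see \cite{MR} for supercritical problems and \cite{Ta} for their use in high dimension. We also use Levine's concavity argument \cite{Le}, the local smoothing effect in the dual form of \cite{KPV}, the Bargmann--Fock reproducing kernel, and a doubling argument in the manner of \cite{PQS}.

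\medskip
Section \ref{rig} contains the statement and the proof of a rigidity theorem for envelopes. Theorem \ref{main} is deduced from it in Section \ref{dyn}.

\section{The rigidity theorem}\label{rig}

\subsection{The setting}
All functions are radial, and solutions take their values in $\tilde H^d$. They are therefore classical. We put
$$r=|x|,\qquad y=\log r,\qquad z=r^2/d,\qquad \nu=d/2 .$$
A prime on a function of the radius means $\partial_y=r\partial_r=2z\partial_z$. A subscript on $r$ is inherited by $y$ and $z$. The scalar product $\langle\cdot,\cdot\rangle$ and the norm $\|\cdot\|$ are those of $L^2(r^{d-1}dr)$. The constants $c,C>0$ may depend on $p$, but not on $d$ or on the solution. The constants implied in $O(1/p)$, $O(p^{-2})$ and $O(d/p)$ are absolute.

With $\psi=u+iv$, equation \eqref{eq} reads
\begin{equation}\label{uv}
u_t=Tv,\qquad v_t=-Tu+u^p .
\end{equation}
The radial eigenfunctions of $T$ are $e_j(r)=e^{-r^2/2}\,{}_1F_1(-j;\nu;r^2)$, $j\geq0$, with eigenvalues $4j+d$. Hence $e^{-i\pi T/2}$ acts on radial functions as multiplication by $\vartheta=e^{-i\pi d/2}$. We fix once and for all
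$$k=65,\qquad\text{so that }\vartheta^k=\vartheta .$$

Let $\zeta(z)=p^{-1}\zeta_0(pz)$, where $\zeta_0$ is a fixed smooth function equal to the identity on $[0,2]$ and constant on $[3,\infty)$. For large $p$, let $m(z)$ and $b(z)$ be the small solutions of
\begin{equation}\label{mb}
pb+m=1,\qquad m(1-m)=k\,b(1-b)+(k-1)\zeta^2 .
\end{equation}
Then $m=k/p+O(p^{-2})$ and $b=1/p+O(p^{-2})$, with $b\le1/p$, and each $y$-derivative of $m$ or $b$ is $O(p^{-2})$. Set
$$\Omega=\frac{b(1-b)}z+z,\qquad \gamma=-z\Omega'=2b(1-b)-(1-2b)b'-2z^2 .$$
The number $d\Omega$ is the time frequency of a linear wave which behaves locally like $r^{-bd}$. For $z\le2/p$, \eqref{mb} gives the matching relations
\begin{equation}\label{match}
\frac{m(1-m)}z+z=k\Omega,\qquad 2m(1-m)-(1-2m)m'-2z^2=k\gamma .
\end{equation}

The envelope $f_0(r)$ is defined by $f_0'=-db f_0$ and $f_0(\sqrt d)=1$. We compare a solution with it on the boxes
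$$Q(t_1,r_1)=\{|t-t_1|\le\ell(r_1),\ |y-y_1|\le d^{-1/2}\},\qquad \ell(r)=\min(zd^{-1/2},1).$$
Writing $\operatorname{avg}_Q$ for the mean with respect to $dt\,dy$, we put
$$\A(t_1,r_1)=\Big(\operatorname{avg}_{Q(t_1,r_1)}|\psi/f_0|^2\Big)^{1/2},\qquad \A(t_1)=\sup_{r_1>0}\A(t_1,r_1).$$

\begin{theorem}\label{rigid}
Let $p\ge p_0$ be odd, $d\ge d_0(p)$, $L=p^d$ and $A>0$. No radial solution of \eqref{eq}, defined on $[-L-1,L(1+A^{1-p})+1]$, satisfies both
$$\A(0)\ge A/4\qquad\text{and}\qquad \A(t)\le A\ \text{ for all }-L\le t\le L(1+A^{1-p}).$$
\end{theorem}

\subsection{Virial and regularity estimates}
Let $w(r)>0$ be a weight, and set $B=w'/w$ and $\kappa=d-1-B$. The momentum identity for the vector field $wr^{1-d}\partial_r$ reads
\begin{equation}\label{vir}
-\frac{d}{dt}\int w\Im(\bar\psi\psi')\,dy=\int\Big(2\kappa|\psi'|^2+(2r^4+\mathcal V)|\psi|^2+\frac{p-1}{p+1}Br^2u^{p+1}\Big)\frac w{r^2}\,dy,
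\end{equation}
where $\mathcal V=\frac1{2w}(\partial_y-d)(\partial_y-2)(Bw)$. We use it only for $4\le B\le d/2$, so there are no boundary terms. In this range the kinetic term and the nonlinear term have the same sign.

\begin{lemma}\label{core}
Let $0<\rho\le d$, and let $\psi$ be defined for $|t-t_1|\le d^2\rho^2$. Then
$$\iint_{|t-t_1|\le\rho^2}\big(r|\psi|^2+r^3u^{p+1}\big)\,dr\,dt\le d^C\big(\rho^{4-\frac4{p-1}}+H\big),$$
where $H=\rho^{-4}\iint_{|t-t_1|\le d^2\rho^2}\min(1,r/\rho)^d\,r^5|\psi|^2\,dr\,dt$.
\end{lemma}

\begin{proof}
Let $\theta=\theta_1^d$ with $\theta_1=(1-|t-t_1|/(d^2\rho^2))_+$. Denote by $X,Y,Z,P,S$ the integrals with respect to $dr\,dt$ of
$$\theta r^3|\psi_r|^2,\qquad \theta r|\psi|^2,\qquad\theta r^5|\psi|^2,\qquad\theta r^3u^{p+1},\qquad \frac{\dot\theta^2}\theta r^5|\psi|^2 .$$
Let $Y_u,Y_v,Z_u$ be the same quantities with $u$ or $v$ in place of $\psi$. We have $\dot\theta^2/\theta=d^{-2}\rho^{-4}\theta_1^{d-2}$. Separating the regions $r^2\le\theta_1\rho^2$ and $r^2>\theta_1\rho^2$ gives $S\le d^{-2}Y+H$.

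For $w=r^4$ we have $\kappa=d-5$ and $\mathcal V=-4(d-4)$. So \eqref{vir}, integrated against $\theta$, gives
$$dX+P\le4dY+S .$$
Next, \eqref{uv} implies
$$\frac d{dt}\int r^3uv\,dr=\mathcal Q(v)-\mathcal Q(u)+\int r^3u^{p+1}dr,\qquad \mathcal Q(u)=\int\big(r^3u_r^2+(d-4)ru^2+r^5u^2\big)dr .$$
Hence $(d-4)Y_v\le X+dY_u+Z_u+Y+S$. For large $d$, these three inequalities give $Y+P\le d^C(Y_u+Z_u+H)$.

The part of $Y_u+Z_u$ with $r\ge\rho$ is at most $d^CH$. In the part with $r\le\rho$, we use $r^4\le d^4$ and Young's inequality in the form $d^Cru^2\le\frac12r^3u^{p+1}+d^{C'}r^{\frac{p-5}{p-1}}$. The lemma follows, since $\theta\ge c$ for $|t-t_1|\le\rho^2$.
\end{proof}

\begin{lemma}\label{carl}
Let $\mu(y)\in[c,1/2]$ be smooth, with derivatives bounded independently of $d$. Let $w'=d\mu w$ and $\Phi=\sqrt{\kappa w}\,\psi/r$. For every compactly supported Lipschitz function $\theta(t)\ge0$,
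$$\iint\theta\big(|\Phi'|^2+(dq-C)|\Phi|^2\big)dy\,dt\le C\iint\frac{\dot\theta^2}{\theta}z^2|\Phi|^2dy\,dt,\qquad q=\frac{\mu'(1-\mu)-\mu(2-\mu)+4z^2}{2(1-\mu)} .$$
\end{lemma}

\begin{proof}
Here $B=d\mu$. Write $\Phi=e^\Sigma\psi$, so that $2\Sigma'=B-2-B'/\kappa$. We have
$$\int e^{2\Sigma}|\psi'|^2dy=\int\big(|\Phi'|^2+(\Sigma'^2+\Sigma'')|\Phi|^2\big)dy,$$
and $2\mathcal V=(B-d)B^2+2B(d-B)+(3B-d)B'+O(d)$. After discarding the nonlinear term, the right-hand side of \eqref{vir} becomes the integral of $2|\Phi'|^2$ plus $|\Phi|^2$ times
$$2\Sigma'^2+2\Sigma''+\frac{\mathcal V+2r^4}\kappa=\frac{B'(d-B)-B(2d-B)+4r^4}{2\kappa}+O(1)\ge dq-C .$$
Integrate against $\theta$. The left-hand side gives $\iint\dot\theta\,\kappa^{-1}r^2\Im(\bar\Phi\Phi')$, which is bounded by $\iint\theta|\Phi'|^2+C\iint(\dot\theta^2/\theta)z^2|\Phi|^2$.
\end{proof}

Away from the origin the equation is one-dimensional, and we need the following small data estimate.

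\begin{lemma}\label{reg}
There is $\delta_0>0$ with the following property. Let $V$ be a $C^1_tC^2_x$ function on $[-2,2]^2$ with $|iV_t+V_{xx}|\le4(|V|^p+|V|+|V_x|)$. If $\delta:=\|V\|_{L^2}+\|V_x\|_{L^2}\le\delta_0$, then $\|V\|_{L^{2p}([-1,1]^2)}\le C\delta$.
\end{lemma}

\begin{proof}
Choose $t_0,x_1\in(-2,-1)$ and $x_2\in(1,2)$ such that $\|V(t_0)\|_{H^1}$ and $\|V_x(\cdot,x_j)\|_{L^2}$ are at most $C\delta$. Extend $V$ from $[x_1,x_2]$ by even reflections. Then multiply it by a cutoff equal to one near $[x_1,x_2]$ and supported in $(x_1-1,x_2+1)$. The resulting function satisfies
$$i\tilde V_t+\tilde V_{xx}=F+h_1(t)\delta_{x_1}+h_2(t)\delta_{x_2},$$
where $\|h_j\|_{L^2}\le C\delta$ and $F$ is supported in $|x|\le3$. If $n(t)=\|\tilde V\|_{L^{2p}([t_0,t]\times\R)}$, then $\|F\|_{L^2([t_0,t]\times\R)}\le C(\delta+n(t)^p)$.

For $h\in L^2(-2,2)$ and any $x'$,
$$\Big\|\int e^{-it\partial_x^2}\delta_{x'}\,h(t)\,dt\Big\|_{H^{1/2}}^2=C\int\langle\xi\rangle|\hat h(-\xi^2)|^2d\xi\le C\|h\|_{L^2}^2 .$$
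The Strichartz and Sobolev inequalities give $\|e^{it\partial_x^2}V_0\|_{L^{2p}(\R^2)}\le C\|V_0\|_{H^{1/2}}$. By the Christ--Kiselev lemma \cite{CK}, a bounded integral operator from $L^2_t$ to $L^{2p}_t$ stays bounded when its kernel is restricted to earlier times. So the Duhamel term of $h\delta_{x'}$ is bounded in $L^{2p}$ by $C\|h\|_{L^2}$. Since $F=\int F(t,x')\delta_{x'}dx'$, we obtain $n(t)\le C(\delta+n(t)^p)$, and we conclude by continuity in $t$.
\end{proof}

\subsection{The limit model}
As $d\to\infty$ we shall meet the following equation on $\R^2$, with $\alpha>0$:
\begin{equation}\label{CR}
iU_\tau+\alpha U_X+\gamma XU=0 .
\end{equation}
We call it the equation with parameters $(\alpha,\gamma)$.

\begin{lemma}\label{fock}
{\rm(a)} If $\gamma<0$, every bounded solution of \eqref{CR} vanishes.

{\rm(b)} There is an absolute $\delta>0$ such that the following holds for large $p$. Let $\gamma>0$ and $\alpha,\tilde\alpha\in[1-\delta,1]$, and let $U\ne0$ be a bounded solution of \eqref{CR}. Let $\Gamma\in\mathcal S(\R^2)$ be the exponential of a quadratic form, and assume that it solves the equation with parameters $(\tilde\alpha,k\gamma)$. Then, for some $\tau_0\in\R$,
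$$\iint|U|^{p-k}U^k\,\overline{\Gamma(\tau-\tau_0,X)}\,d\tau\,dX\ne0 .$$
\end{lemma}

\begin{proof}
(a) Decomposing $U$ on the modes $e^{-i\xi\tau}$, we get $\hat U(\xi,0)=e^{(\gamma X^2/2+\xi X)/\alpha}\hat U(\xi,X)$. Test against a function in $C_c^\infty(\R_\xi)$ and let $X\to\infty$.

(b) By scaling we may assume that $\gamma=1$ and $\|U\|_{L^\infty}=1$. Put $S=|U|^{p-k}U^k$, and suppose that all the integrals vanish. Each $a\in\mathcal S(\R)$ defines a Schwartz solution with parameters $(\tilde\alpha,k)$, namely
$$\int a(\xi)e^{-i\xi\tau}e^{-(kX+\xi)^2/(2k\tilde\alpha)}d\xi .$$
Pairing this solution with $S$ defines a tempered distribution in the variable $\xi$. The amplitude $a$ of $\Gamma$ is a Gaussian, which has no zeros, and translation in $\tau$ multiplies it by $e^{i\xi\tau_0}$. So this distribution is zero.

For $Z=(\tau,X)$ and $Z_1=(\tau_1,X_1)$, define
$$\Pi_\alpha(Z,Z_1)=\frac k{2\pi}\exp\Big(-\frac{k(X-X_1)^2}{4\alpha}-\frac{k\alpha(\tau-\tau_1)^2}4+\frac{ik}2(X+X_1)(\tau-\tau_1)\Big).$$
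As a function of $Z$, this is a Gaussian solution with parameters $(\alpha,k)$. In particular $S$ is orthogonal to $\Pi_{\tilde\alpha}(\cdot,Z_1)$ for every $Z_1$.

The function $V=U^k$ is a bounded solution with parameters $(\alpha,k)$. The quotient $V/\Pi_\alpha(\cdot,Z_1)$ is holomorphic in $\sqrt\alpha\,\tau-iX/\sqrt\alpha$, so the mean value property gives $\Pi_\alpha V=V$, where $\Pi_\alpha$ now denotes the integral operator. Applying $\partial_X$ and $\partial_\tau-ikX$ to this formula shows that $|V|$ is Lipschitz, with an absolute constant.

Choose $Z_0$ with $|V(Z_0)|\ge0.9$, and let $\chi=e^{-\delta|Z-Z_0|}$. The Gaussian decay of the kernels gives
$$|\Pi_{\tilde\alpha}(\chi V)-\chi V|\le|(\Pi_{\tilde\alpha}-\Pi_\alpha)(\chi V)|+|[\Pi_\alpha,\chi]V|\le C_1\delta\chi,$$
with $C_1$ absolute. Since $S$ is orthogonal to $\Pi_{\tilde\alpha}(\chi V)$, and $S\bar V=|U|^p|V|$, we deduce
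$$\iint\chi|U|^p|V|\le C_1\delta\iint\chi|U|^p .$$
Fix $\delta<1/(4C_1)$. We have $|U|^p\ge0.8^{p/k}$ on a disc of fixed radius around $Z_0$, while $|U|^p\le2^{-p/k}$ where $|V|\le1/2$. So, for large $p$, the left-hand side is at least $\frac14\iint\chi|U|^p$. This is a contradiction.
\end{proof}

\subsection{The solution near a point of contact}
We begin the proof of Theorem \ref{rigid}. We fix a large odd $p$, and we assume that the theorem fails for a sequence of dimensions $d\to\infty$. We pass to subsequences freely, and $d$ is always large. Put $f=Af_0$, choose $r_*$ with $\A(0,r_*)\ge A/5$, and write $f_*,m_*,\Omega_*$ for the values at $r_*$.

A time is called \emph{admissible} if it lies in $[-L/2,L/2+LA^{1-p}]$. All the estimates below are centered at admissible times, and they involve only times within a distance $d^5$ of their center. For an interval $I$ of such times, the hypothesis gives
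\begin{equation}\label{env}
\int_I\int_{|y-y_1|\le d^{-1/2}}|\psi/f|^2dy\,dt\le Cd^{-1/2}(|I|+\ell(r_1)).
\end{equation}
To estimate a weighted integral, we cut the $y$-axis into intervals of length $d^{-1/2}$ and replace the weight by its supremum on each of them. Our weights decay exponentially away from their maximum, so the summation costs at most a power of $d$. For example, Lemma \ref{core} and \eqref{env} give, for $\rho\le d$,
\begin{equation}\label{core2}
\iint_{|t-t_1|\le\rho^2}\big(r|\psi|^2+r^3u^{p+1}\big)\,dr\,dt\le d^C\rho^4\big(\rho^{-\frac4{p-1}}+f(\rho)^2\big).
\end{equation}

\begin{lemma}\label{grad}
On every box $Q=Q(t_1,r_1)$,
$$\operatorname{avg}_Q\big(|(\psi/f)'|^2+dz^2|\psi/f|^2\big)\le C(d+z_1^2).$$
In particular $z_*\le C$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{carl} with $\mu=2b-p^{-1}\tanh(y-y_1)$ and $\theta=\theta_0((t-t_1)/\ell(r_1))^2$, where $\theta_0$ is a bump function equal to one on $[-1,1]$. Then $q\ge z^2-C$ and $z^2\dot\theta^2/\theta\le C(z/z_1)^2(d+z_1^2)$.

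Up to a constant factor, $\Phi=h\,\psi/f$ with $h=\sqrt{\kappa/d}\,(r_1/r)\cosh(y-y_1)^{-d/(2p)}$. On $Q$, the function $h$ is comparable to one and $h'=O(\sqrt d)$. Moreover $h$ is concentrated at the scale $d^{-1/2}$, so \eqref{env} bounds $\iint_{\operatorname{supp}\theta}(1+z^2/z_1^2)|\Phi|^2$ by $C|Q|$. This proves the inequality. On $Q(0,r_*)$ it gives $1\le C(z_*^{-2}+d^{-1})$.
\end{proof}

\begin{lemma}\label{weak}
We have $f_*\le e^{-cd}\,r_*^{-2/(p-1)}$.
\end{lemma}

\begin{proof}
Let $I_0=[y_*-1,y_*+\frac1{10}]$. Choose $\mu$ nondecreasing, with values in $[e^{-4}/p,\,3/(2p)]$, and equal to $p^{-1}e^{3(y-y_*)}$ on $I_0$. Then $q\ge c$ on $I_0$, and $q\ge-C$ everywhere. Normalize $w(r_*)=1$.

Apply Lemma \ref{carl} with $\theta=(1-|t|/r_*^2)_+^d$. We have $z_*^2\dot\theta^2/\theta\le4\theta+2^{2-d}$. Absorbing the terms of order $\theta|\Phi|^2$ on $I_0$, we get
$$\iint_{y\in I_0}\theta|\Phi|^2\le d^C\iint_{|t|\le r_*^2}\Big(2^{-d}\mathbf 1_{I_0}+\big(1+z^2/z_*^2\big)\mathbf 1_{\R\setminus I_0}\Big)|\Phi|^2 .$$
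The box $Q(0,r_*)$ shows that the left-hand side is at least $e^{-C\sqrt d}f_*^2$. We estimate the right-hand side in three regions.

On $I_0$ we have $wf^2\le e^{2d/p}f_*^2$. For $y\ge y_*$, the function $wf^2$ decreases at a logarithmic rate at least $d/(3p)$. By \eqref{env}, the interval $I_0$ and the half-line to its right therefore contribute at most $e^{-cd}f_*^2$. To the left of $I_0$ we have $w\le e^{-cd}(r/r_*)^4$. By \eqref{core2} with $\rho=r_*$, this region contributes at most $e^{-cd}(r_*^{-4/(p-1)}+f_*^2)$. The lemma follows.
\end{proof}

The function $fr^{2/(p-1)}$ decreases at a logarithmic rate between $d/(2p)$ and $d/p$. Let $r_0$ be the radius at which it equals $d^{-C_0}$, where $C_0$ is a large constant. By Lemma \ref{weak},
\begin{equation}\label{r0}
r_0\le e^{-3c_1}r_*\qquad\text{for some }c_1>0\text{ independent of }d .
\end{equation}

Near a radius $r\ge r_0$, rescale space by $h=r/(d(1+z))$, time by $h^2$, and $\psi$ by $h^{2/(p-1)}$. The rescaled function satisfies the differential inequality of Lemma \ref{reg}. By \eqref{env} and Lemma \ref{grad}, the corresponding $\delta$ is at most $(d(1+z))^Ch^{2/(p-1)}f(r)$, which is less than $\delta_0$ if $C_0$ is large. Since $f$ varies by a bounded factor over a distance $h$, we obtain
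\begin{equation}\label{L2p}
\operatorname{avg}_Q|\psi/f|^{2p}\le(d(1+z_1))^C\qquad\text{for all boxes }Q=Q(t_1,r_1)\subset\{r\ge r_0\}.
\end{equation}
In the remaining region, \eqref{core2} and H\"older's inequality give
\begin{equation}\label{in}
\int_{|t-t_1|\le r_0^2}\int_0^{r_0}r^3|u|^p\,dr\,dt\le d^Cr_0^6f(r_0)^p .
\end{equation}

The \emph{profile} of $\psi$ at $(t_1,r_1)$ is the function
$$U(\tau,X)=e^{id\Omega(z_1)(t-t_1)}\frac{\psi(t,r)}{f(r)},\qquad t=t_1+\frac{z_1\tau}{\sqrt d},\quad r=r_1\Big(1+\frac X{\sqrt d}\Big).$$

\begin{lemma}\label{comp}
The profiles with $t_1$ admissible and $|y_1-y_*|\le c_1$ are uniformly bounded in $L^{p+1}_{\rm loc}(\R^2)$. Any sequence of them, with $d\to\infty$, has a subsequence which converges in $L^{p+1}_{\rm loc}$. The limit is a bounded solution of \eqref{CR} with $\alpha=\lim(1-2b(z_1))$ and $\gamma=\lim\gamma(z_1)$.
\end{lemma}

\begin{proof}
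Put $\eta=d^{-1/2}$. A direct computation gives $iU_\tau+\eta U_{XX}+a_1U_X+a_0U=F$, where
\begin{gather*}
a_1=\Big(1-2b-\frac1d\Big)\frac{r_1}r=1-2b(z_1)+O(\eta),\\
a_0=\sqrt d\,z_1\big(\Omega(z_1)-\Omega(z)\big)+\eta(2b-b')\frac{z_1}z=\gamma(z_1)X+O(\eta).
\end{gather*}
The errors are $O(\eta)$ in $C^\infty_{\rm loc}$. Also $|F|\le z_1f^{p-1}|U|^p$, so $F=O(e^{-cd})$ in $L^2_{\rm loc}$ by \eqref{r0} and \eqref{L2p}. By \eqref{env} and Lemma \ref{grad}, $U$ and $U_X$ are bounded in $L^2_{\rm loc}$.

Let $\xi=(\xi_1,\xi_2)$ be the variable dual to $(\tau,X)$. Let $E_n$ be the space $L^2(\R^2)$ with the Fourier weight $\min(\eta^{-1},\langle\xi\rangle^{1/2})^n$. Multiplication by a function in $C_c^\infty$ is bounded on $E_n$ uniformly in $\eta$, and $\eta\|V\|_{E_n}\le\|V\|_{E_{n-1}}$.

Let $P=i\partial_\tau+\eta\partial_X^2+(1-2b(z_1))\partial_X$. Its symbol satisfies $1+|P(\xi)|\ge c(\langle\xi\rangle^{1/2}+|\xi_2|)$, uniformly in $\eta$. Hence
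$$\|V\|_{E_{n+1}}+\|V_X\|_{E_n}\le C\big(\|PV\|_{E_n}+\|V\|_{E_n}\big).$$
For a cutoff $\chi$, the function $P(\chi U)$ is a combination of $F$, $U$ and $\eta U_X$ with uniformly smooth, compactly supported coefficients. By induction on $n$, the function $U$ is locally bounded in $E_{n+1}$, and $U_X$ in $E_n$, for every $n$.

Cutting at the frequency $\eta^{-2}$, we can write $\chi U=U^\flat+U^\sharp$. Here $U^\flat$ is bounded in $H^2(\R^2)\subset L^\infty$, and $\|U^\sharp\|_{L^2}=O(\eta^n)$ for every $n$. By \eqref{L2p}, $\|U^\sharp\|_{L^{2p}}\le d^C$. Interpolating, $U^\sharp\to0$ in $L^{p+1}$. This gives the bound and the compactness. The $L^\infty$ bound on $U^\flat$ does not depend on $(t_1,r_1)$, so every limit is bounded on the whole plane.
\end{proof}

From now on, $(\tau,X)$ are the variables attached to $(0,r_*)$. Let $U_n$ be $\vartheta^{-n}$ times the profile at $(n\pi/2,r_*)$. We may assume that $z_*$ converges and that $U_0\to U$. The limit $U$ is not zero, because $\A(0,r_*)\ge A/5$.

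We next compare these profiles with linear solutions. Fix $h_2\in C_c^\infty(\R)$, and $h_1\in\mathcal S(\R)$ such that $\hat h_1(\xi)=\int h_1e^{-i\xi\tau}d\tau$ has compact support. For $\varphi=\sum_ja_je_j$, put
\begin{align}
J(\varphi)&=\iint h_1(\tau)h_2(X)\,e^{id\Omega_*t}\,\frac{(e^{-itT}\varphi)(r)}{f(r)}\,d\tau\,dX\nonumber\\
&=\sum_{j\geq0}a_j\,\hat h_1\Big(\frac{(4j+d-d\Omega_*)z_*}{\sqrt d}\Big)\int h_2(X)\frac{e_j(r)}{f(r)}\,dX .\label{J}
\end{align}
Write $\Psi(t)=e^{itT}\psi(t)$.

\begin{lemma}\label{free}
For each admissible time $n\pi/2$ there is $t_n$, with $|t_n-n\pi/2|\le z_*$, such that the following holds. If $U_n\to\tilde U$ along a sequence $n=n(d)$, then $J(\Psi(t_n))\to\iint h_1h_2\tilde U$.
\end{lemma}

\begin{proof}
Let $\chi(r)$ be a smooth cutoff which vanishes for $r\le e^{-2c_1}r_*$ and equals one for $r\ge e^{-c_1}r_*$. Then
$$S:=(i\partial_t-T)(\chi\psi)=-\chi u^p+2\chi_r\psi_r+(\Delta\chi)\psi .$$
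The function $fr^\nu$ increases, and $f^pr^\nu$ decreases, at a logarithmic rate at least $d/3$. Also $f^p\le fr^{-2}$ for $r\ge r_0$. So \eqref{env}, Lemma \ref{grad} and \eqref{L2p} give, for every interval $I$ of length $r_*^2$,
$$\int_I\|\langle r/r_*\rangle^3S\|\,dt\le e^{-cd}f_*r_*^\nu .$$
By \eqref{env}, we can also choose $t_n$ such that $\|(1-\chi)\psi(t_n)\|\le e^{-cd}f_*r_*^\nu$.

Mehler's formula gives $\|e^{-itT}\|_{L^1\to L^\infty}\le(2\pi|\sin2t|)^{-\nu}$. Interpolate this with unitarity at the exponent $q$ such that $d(\frac12-\frac1q)=2$. Since $\|\langle x/r_*\rangle^{-3}\|_{L^{d/2}(\R^d)}\le Cr_*^2$, H\"older's inequality yields
$$\|\langle r/r_*\rangle^{-3}e^{-itT}\langle r/r_*\rangle^{-3}\|_{L^2\to L^2}\le C\min\big(1,\,r_*^4/\sin^22t\big).$$
Duhamel's formula for $\chi\psi$ now shows that
$$\big\|\langle r/r_*\rangle^{-3}\big(\chi\psi(t)-e^{-itT}\Psi(t_n)\big)\big\|\le e^{-cd}f_*r_*^\nu\qquad\text{for }|t-n\pi/2|\le2 .$$

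For bounded $X$ we have $\chi=1$, and $fr^\nu$ varies by a factor at most $e^{C\sqrt d}$. So, at these times, $(\psi-e^{-itT}\Psi(t_n))/f$ is exponentially small in $L^2_{\rm loc}(dX)$. The linear solution is multiplied by $\vartheta$ after each time $\pi/2$. Consequently its profile at $(0,r_*)$ tends to $\tilde U$ in $L^2_{\rm loc}$. This profile is also bounded in $L^2$ on unit squares, uniformly in $\tau\in\R$, for $X$ in the support of $h_2$. The lemma follows.
\end{proof}

\begin{lemma}\label{small}
We have $\lim z_*<2/p$.
\end{lemma}

\begin{proof}
If $\lim z_*\ge1/2$, then $\gamma<0$, and Lemma \ref{fock}(a) gives $U=0$. If $3/(2p)\le\lim z_*\le1/2$, then $\lim\Omega_*<1$. Every term of \eqref{J} then vanishes for large $d$, so $U=0$ by Lemma \ref{free}. Both cases are impossible.
\end{proof}

In particular $\gamma=\lim\gamma(z_*)>0$, and \eqref{match} holds at $z_*$.

\subsection{Growth of the harmonic}
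We test the equation against the Gaussian solutions of $iG_t=TG$. For $K\ge2$, these are
$$G_K(t,r)=(\cos2t+iK\sin2t)^{-\nu}\exp\Big(-\frac{r^2}2\,\frac{K\cos2t+i\sin2t}{\cos2t+iK\sin2t}\Big).$$
Their modulus is $|G_K|=\Lambda^{-d/4}e^{-Kr^2/(2\Lambda)}$, where $\Lambda=1+(K^2-1)\sin^22t$. For any $t'$,
\begin{equation}\label{test}
\frac d{dt}\langle\psi(t),G_K(t-t')\rangle=i\langle u^p,G_K(t-t')\rangle .
\end{equation}
We use the two values
$$K_1=\frac4{pz_*},\qquad K_2=\frac{m_*}{z_*},$$
which are both at least $2$. The first one controls the frequency $d\Omega_*$, and the second one detects the frequency $kd\Omega_*$.

Put $\Xi_K(y)=\int_{y_*}^ym-Kz/2$. Since $pb+m=1$ and $m\le1/10$,
\begin{equation}\label{wt}
f^pr^d|G_K|\le f_*^pr_*^d\,\Lambda^{-d/5}\exp\big(d\,\Xi_K(y-\tfrac12\log\Lambda)\big).
\end{equation}
Both functions $\Xi_K$ decrease at least linearly at infinity, and $\max\Xi_{K_1}=O(1/p)$. Since $m'=O(p^{-2})$, we also have
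$$\Xi_{K_2}(y)\le-m_*/2-c\min\big(|y-y_*|,|y-y_*|^2\big).$$
Finally, we set
$$R=z_*f_*^{p-1},\qquad \sigma=d^{-1}Rf_*r_*^de^{-m_*\nu},\qquad N=\lceil R^{-1}m_*^{-\nu}\rceil .$$
Lemma \ref{weak} gives $R\le1$. Since $z_*\le1$, the definition of $f_0$ gives $R\ge A^{p-1}$. Hence $m_*^{-\nu}\le N\le2p^\nu A^{1-p}$, and the times $n\pi/2$ with $0\le n\le N$ are admissible.

\begin{lemma}\label{abs}
For $K\in\{K_1,K_2\}$, any $t'$, and any admissible interval $I$ of length $\pi/2$,
$$\int_I\int|u|^p\,|G_K(t-t',r)|\,r^{d-1}dr\,dt\le d^CRf_*r_*^d\exp(d\max\Xi_K).$$
Suppose moreover that $K=K_2$, that $|t'|\le Cz_*/\sqrt d$, and that $I$ is centered at $n\pi/2$. Then, in the variables attached to $(n\pi/2,r_*)$, the region $|\tau|+|X|\ge d^{1/10}$ contributes $o(\sigma)$.
\end{lemma}

\begin{proof}
Cut $I\times\{r\ge r_0\}$ into cells of length $z_*/\sqrt d$ in $t$ and $d^{-1/2}$ in $y$. By \eqref{L2p}, the integral of $|\psi/f|^p\,dt\,dy$ over a cell is at most $d^Cz_*(1+z/z_*)^C$. We multiply by the supremum of \eqref{wt} on the cell and sum. The factor $(1+z/z_*)^C$ is absorbed by the decay in $\Lambda$ and in $y-\frac12\log\Lambda$. The sum over the times converges because $(K^2-1)z_*^2\ge c$.

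On $r\le r_0$, the function $r^{d-4}|G_K|$ is increasing. By \eqref{in}, this region therefore contributes at most $d^Cz_*$ times the sum, over the time intervals, of the supremum of \eqref{wt} at $r=r_0$. This proves the first assertion.

For $K=K_2$, in the region of the second assertion, the right-hand side of \eqref{wt} is smaller than its maximum by a factor $\exp(-cd^{1/5})$. By \eqref{r0}, this includes $r=r_0$. The factor absorbs all powers of $d$.
\end{proof}

The next lemma says that the profile is frozen during $N$ periods.

\begin{lemma}\label{frozen}
For every sequence $n=n(d)\in[0,N]$, we have $U_n\to U$ in $L^{p+1}_{\rm loc}$.
\end{lemma}

\begin{proof}
By Lemmas \ref{comp} and \ref{free}, it is enough to prove that $J(\varphi)\to0$, where $\varphi=\Psi(t_n)-\Psi(t_0)=\sum a_je_j$. Let $x=(K_1-1)/(K_1+1)$, and let $\mathsf\Gamma$ denote Euler's function. The generating function of the Laguerre polynomials gives
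$$\sum_ja_jx^je^{-i(4j+d)t'}=\frac2{\mathsf\Gamma(\nu)}\Big(\frac{K_1+1}2\Big)^\nu\langle\varphi,G_{K_1}(-t')\rangle .$$
We bound the right-hand side by \eqref{test} and Lemma \ref{abs}, over at most $N+2$ periods. We use $r_*^d=(2\nu z_*)^\nu$, $(K_1+1)z_*\le6/p$, $NR\le2m_*^{-\nu}$ and Stirling's formula. The result is
\begin{equation}\label{circ}
\sup_{|\xi|=x}\Big|\sum_ja_j\xi^j\Big|\le d^Ce^{O(d/p)}\Big(\frac{6e}{pm_*}\Big)^\nu f_* .
\end{equation}

By \eqref{J}, $J(\varphi)=\sum a_jx^j\mathfrak s(j)$, where
$$\mathfrak s(j)=\hat h_1\Big(\frac{4(j-j_*)}D\Big)\cdot x^{-j}\int h_2(X)\frac{e_j(r)}{f(r)}\,dX,\qquad j_*=\frac{d(\Omega_*-1)}4,\quad D=\frac{\sqrt d}{z_*}\ge1 .$$
The factor which multiplies $\hat h_1$ is an entire function of $j$, and we estimate it for $|j-j_*|\le CD$. We have $\Omega_*\le K_1/4+z_*\le K_1/3$ and $\log(1/x)\le4/K_1$, so $|x^{-j}|\le e^{d/3+C\sqrt d}$. The hypergeometric series gives $|e_j(r)|\le\exp(r^2\max(1,|j|/\nu))=e^{O(d/p)}$. Finally, $1/f\le e^{C\sqrt d}/f_*$ on the support of $h_2$.

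By Cauchy's inequalities, the functions $\mathfrak s$, $D\,\partial_j\mathfrak s$ and $D^2\partial_j^2\mathfrak s$ are bounded on $\R$ by $e^{d/3+O(d/p)}/f_*$. They are supported in an interval of length $CD$. Two summations by parts then bound $\sum_{j\in\mathbb Z}\mathfrak s(j)e^{-ij\theta}$ in $L^1(0,2\pi)$ by the same quantity, up to a constant. Together with \eqref{circ}, this yields
$$|J(\varphi)|\le d^Ce^{O(d/p)}\Big(\frac{6e^{5/3}}{pm_*}\Big)^\nu .$$
For large $p$ we have $pm_*\ge64>2\cdot6e^{5/3}$, so the right-hand side tends to zero.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{rigid}]
For $K|t|$ small and $Kz$ bounded, Taylor's formula gives
$$\frac1d\log G_K=-\frac{Kz}2-it\big(K-(K^2-1)z\big)-(K^2-1)(1-2Kz)t^2+O(K^3|t|^3).$$
For $K=K_2$ and $z=z_*$, the coefficient of $-it$ equals $k\Omega_*$, by \eqref{match}. Moreover $\Xi_{K_2}'(y_*)=0$. Therefore, locally uniformly in $(\tau,X)$,
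\begin{equation}\label{lim}
\frac{f^pr^{d-1}G_{K_2}(t,r)\,e^{ikd\Omega_*t}}{f_*^pr_*^{d-1}e^{-m_*\nu}}\longrightarrow\Gamma(\tau,X)=\exp\big(-\lambda\tilde\alpha\tau^2+2i\lambda\tau X-\beta X^2\big).
\end{equation}
Here $\tilde\alpha$, $\lambda$ and $\beta$ are the limits at $z_*$ of $1-2m$, $m^2-z^2$ and $m-m'/2$. They are positive. The second relation in \eqref{match} reads $2\lambda+2\tilde\alpha\beta=k\gamma$, which means that $\Gamma$ solves the equation with parameters $(\tilde\alpha,k\gamma)$.

For large $p$, both $\alpha$ and $\tilde\alpha$ are close to one. By Lemma \ref{fock}(b), there is $\tau_0$ such that
$$\mathcal I=\iint|U|^{p-k}U^k\,\overline{\Gamma(\tau-\tau_0,X)}\,d\tau\,dX\ne0 .$$
Let $t'=z_*\tau_0/\sqrt d$ and $G(t)=e^{-ikd\Omega_*t'}G_{K_2}(t-t')$. Consider the increments
$$\Delta_n=\int_{|t-n\pi/2|\le\pi/4}\langle u^p,G(t)\rangle\,dt .$$
Write $\cos^p\theta=\sum_{|j|\le p}N_je^{ij\theta}$, where $N_k=2^{-p}\binom p{(p+k)/2}>0$. We claim that
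\begin{equation}\label{incr}
\sup_{0\le n\le N}|\Delta_n/\sigma-N_k\mathcal I|\to0 .
\end{equation}

To see this, take any sequence $n=n(d)\in[0,N]$. We have $G(t+n\pi/2)=\vartheta^nG(t)$ and
$$u^p(t+n\pi/2,r)=f^p\sum_jN_j\,\vartheta^{nj}e^{-ijd\Omega_*t}\,|U_n|^{p-j}U_n^j .$$
By Lemma \ref{abs}, we may restrict the integral to $|\tau|+|X|\le d^{1/10}$. There, \eqref{wt} bounds the normalized weight by $Ce^{-c(\tau^2+X^2)}$, and Lemma \ref{comp} bounds $U_n$ in $L^{p+1}$ on every unit square. So it suffices to pass to the limit on compact sets, where \eqref{lim} and Lemma \ref{frozen} apply.

A term with $j\ne k$ carries the factor $\exp(-i(j-k)\sqrt d\,z_*\Omega_*\tau)$, and $z_*\Omega_*\ge c$. It tends to zero by the Riemann--Lebesgue lemma. In the term $j=k$, the factors $\vartheta^{nk}$ and $\bar\vartheta^n$ cancel. Since $dt\,dr=d^{-1}z_*r_*\,d\tau\,dX$, this proves \eqref{incr}.

Now let $\mathfrak c(t)=\langle\psi(t),G(t)\rangle$. By \eqref{test} and \eqref{incr},
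\begin{equation}\label{low}
|\mathfrak c(N\pi/2-\pi/4)-\mathfrak c(-\pi/4)|\ge cN\sigma\ge c\,d^{-1}f_*r_*^d\,m_*^{-\nu}e^{-m_*\nu}.
\end{equation}
On the other hand, the envelope bounds $\mathfrak c$. For $|t-n\pi/2-t'|\le z_*/\sqrt d$ we have $|G|\le e^{-K_2r^2/(2\Lambda_0)}$, with $\Lambda_0=1+C/d$. We also have $fr^d\le f_*r_*^d$ for $r\le r_*$, and $f\le f_*$ for $r\ge r_*$. Moreover
$$\max_r r^de^{-K_2r^2/(2\Lambda_0)}=r_*^d\Big(\frac{\Lambda_0}{em_*}\Big)^\nu .$$
By \eqref{env}, the mean of $|\mathfrak c|$ on this time interval is thus at most $d^Cf_*r_*^d(em_*)^{-\nu}$. By Lemma \ref{abs}, $\mathfrak c$ varies by at most $d^C\sigma$ over one period. So the left-hand side of \eqref{low} is at most
$$d^C\sigma+d^Cf_*r_*^d\,m_*^{-\nu}e^{-\nu}.$$
Since $N\ge m_*^{-\nu}$ and $m_*\le1/10$, both terms are $o(N\sigma)$. This contradicts \eqref{low}.
\end{proof}

\section{Dynamical consequences}\label{dyn}
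We now fix $p$ and $d$ as in Theorem \ref{rigid}, and we allow the constants to depend on $p$, $d$ and $s$. The first step is to bound $\A$ away from the ends of the interval of existence.

\begin{lemma}\label{univ}
If a radial solution is defined for $|t-t_1|\le d^2+3$, then $\A(t_1)^2\le C(1+|E|)$.
\end{lemma}

\begin{proof}
We first use Levine's argument, with scalar products taken in $L^2(\R^d)$. Let $I=(T^{-1}u,u)$. By \eqref{uv},
\begin{equation}\label{lev}
\dot I=2(u,v),\qquad\ddot I=(p+3)(Tv,v)+(p-1)(Tu,u)-(p+1)E .
\end{equation}
We have $\dot I^2\le4I\,(Tv,v)$ and $I\le(Tu,u)$. Hence, wherever $I>4|E|$,
$$\ddot I\ge\frac{p+3}4\,\frac{\dot I^2}I+\frac{p-1}2I .$$
Suppose that $I>4|E|$ and $\dot I\ge0$ at some time. Then $I$ keeps increasing, and the positive function $Y=I^{-(p-1)/4}$ satisfies $\ddot Y\le-\frac{(p-1)^2}8Y$, with $\dot Y\le0$ initially. This forces $Y$ to vanish within a time $\pi\sqrt2/(p-1)<1$, which is impossible if the solution exists for that long. The case $\dot I\le0$ is symmetric.

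So $I\le4|E|$ for $|t-t_1|\le d^2+2$. Integrating \eqref{lev} against a cutoff in time gives
$$\int_{|t-t_1|\le d^2}\|\psi(t)\|_{L^2}^2\,dt\le C|E| .$$
This bounds $\A(t_1,r_1)$ for $r_1\ge1$, because $f_0^{-2}\le Cr^d$ there. It also bounds the quantity $H$ of Lemma \ref{core} with $\rho=1$. For $r_1\le1$, that lemma gives $\A(t_1,r_1)^2\le Cr_1^{d/p-4}(1+|E|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) For a nonzero solution on $\R$, Lemma \ref{univ} shows that $A=\sup_t\A(t)$ is finite and positive. After a translation in time we have $\A(0)\ge A/4$, which contradicts Theorem \ref{rigid}.

For (ii) and (iii), consider a radial solution with $\|\psi_0\|_s\le1$, defined at least on $[-2,2]$. Suppose that $A_0=\A(t_0)>0$ for some $|t_0|\le1$. Given $t_j$ and $A_j=\A(t_j)$, let
$$I_j=\big[t_j-L,\ t_j+L(1+A_j^{1-p})\big].$$
If the solution exists on the $(d^2+3)$-neighborhood of $I_j$, then Theorem \ref{rigid}, applied with $A=4A_j$, gives $t_{j+1}\in I_j$ with $A_{j+1}>4A_j$. By Lemma \ref{univ}, this process stops after at most $C(1+\log_+(1/A_0))$ steps. Adding the lengths of the intervals, we conclude that
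\begin{equation}\label{alt}
T_-\le C\big(1+\log_+(1/A_0)\big)\qquad\text{or}\qquad T_+\le C\big(1+A_0^{1-p}\big).
\end{equation}

(ii) Let $\delta=\|\psi_0\|_{L^2}\le\e_0$. The local theory in $\tilde H^{s_1}$, with $d/2<s_1<s$, and interpolation give $T_\pm\ge c\delta^{-c}$. If $\e_0$ is small, then for $|t|\le2$ we have $\|\psi(t)\|_{L^2}\ge\delta/2$ and $\|\psi(t)\|_{L^\infty}+\|x\psi(t)\|_{L^2}\le1$. At least half of the mass therefore lies in the region $c\delta\le r\le C/\delta$. Covering this region with boxes, we can choose $t_0$ such that $A_0\ge c\delta^C$.

For small $\delta$, the first alternative in \eqref{alt} is then incompatible with $T_-\ge c\delta^{-c}$. Hence $T_+<\infty$. The symmetry $\psi(t)\mapsto\bar\psi(-t)$ gives $T_-<\infty$.

(iii) The lower bounds come from the local theory. If $\psi$ is the solution with datum $\e\psi_0$, then $\psi/\e\to e^{-itT}\psi_0$ in $C([-2,2],\tilde H^s)$ as $\e\to0$. So $A_0=\A(0)\ge c\e$, with $c$ depending on $\psi_0$. The first alternative in \eqref{alt} again fails for small $\e$, and the second one gives $T_+\le C\e^{1-p}$. The bound on $T_-$ follows by the same symmetry.
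\end{proof}

\begin{thebibliography}{99}
\bibitem{BBGI} D. Bambusi, J. Bernier, B. Gr\'ebert, R. Imekraz, \emph{Almost global existence for Hamiltonian PDEs on compact manifolds}, arXiv:2502.17969.
\bibitem{BDGS} D. Bambusi, J.-M. Delort, B. Gr\'ebert, J. Szeftel, \emph{Almost global existence for Hamiltonian semilinear Klein--Gordon equations with small Cauchy data on Zoll manifolds}, Comm. Pure Appl. Math. 60 (2007).
\bibitem{BG} D. Bambusi, B. Gr\'ebert, \emph{Birkhoff normal form for partial differential equations with tame modulus}, Duke Math. J. 135 (2006).
\bibitem{BGL} D. Bambusi, M. Guardia, B. Langella, \emph{Growth of Sobolev norm for NLS with a multiplicative potential}, arXiv:2612.26677.
\bibitem{BMP} A. Biasi, J. Mas, A. Paredes, \emph{Delayed collapses of BECs in relation to AdS gravity}, arXiv:1610.04866.
\bibitem{BEF} P. Bizo\'n, O. Evnin, F. Ficek, \emph{A nonrelativistic limit for AdS perturbations}, J. High Energy Phys. 12 (2018).
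\bibitem{BR} P. Bizo\'n, A. Rostworowski, \emph{On weakly turbulent instability of anti-de Sitter space}, arXiv:1104.3702.
\bibitem{BCGS} K. Buck, A. Carballeira, J. G\'omez-Serrano, J. Shi, \emph{Blow-up for energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions three, four and five}, arXiv:2609.23685.
\bibitem{Ch} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.
\bibitem{CK} M. Christ, A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).
\bibitem{GHT} P. Germain, Z. Hani, L. Thomann, \emph{On the continuous resonant equation for NLS: I. Deterministic analysis}, arXiv:1501.03760.
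\bibitem{Gl} R. T. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. 18 (1977).
\bibitem{GIP} B. Gr\'ebert, R. Imekraz, \'E. Paturel, \emph{Normal forms for semilinear quantum harmonic oscillators}, Comm. Math. Phys. 291 (2009).
\bibitem{KPV} C. Kenig, G. Ponce, L. Vega, \emph{Small solutions to nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993).
\bibitem{Le} H. A. Levine, \emph{Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$}, Trans. Amer. Math. Soc. 192 (1974).
\bibitem{MR} F. Merle, P. Rapha\"el, \emph{Blow up of the critical norm for some radial $L^2$ super critical nonlinear Schr\"odinger equations}, arXiv:math/0605378.
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. 227 (2022).
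\bibitem{Mo} G. Moschidis, \emph{A proof of the instability of AdS for the Einstein--massless Vlasov system}, Invent. Math. 231 (2023).
\bibitem{OAI} OpenAI, \emph{Stable self-similar blowup for a supercritical defocusing Schr\"odinger equation on the torus}, preprint (2026), github.com/openai/math.
\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, P. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007).
\bibitem{Ta} T. Tao, \emph{A global compact attractor for high-dimensional defocusing non-linear Schr\"odinger equations with potential}, arXiv:0805.1544.
\end{thebibliography}

\end{document}
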